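\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
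\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Fourier-Mukai transforms to large moduli spaces]
{Fourier-Mukai transforms to large moduli spaces and Bridgeland stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K3 surfaces, Bridgeland stability, Fourier-Mukai transforms, Picard bundles}
\subjclass[2020]{14D20, 14F08, 14J42}

\begin{abstract}
The universal family on a moduli space $M$ of stable objects on a K3 surface $X$ defines a Fourier-Mukai functor, which is not an equivalence if $\dim M>2$. We prove that, asymptotically as the Mukai vector of $M$ grows, an object on $X$ is Bridgeland semistable if and only if its transform is a slope semistable bundle on $M$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective K3 surface and $M$ a moduli space of stable sheaves or complexes on $X$ with Mukai vector $w$. A (twisted) universal family $\cE$ gives a functor
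\begin{equation}\label{eq:Phi}
\Phi_w(F):={\bf R}p_{M*}(\cE^\vee\otimes p_X^*F)[1],\qquad F\in{\bf D}(X).
\end{equation}
A basic problem is to decide for which $F$ the transform $\Phi_w(F)$ is a stable sheaf.

If $\la w^2\ra=0$, then $M$ is a K3 surface, $\Phi_w$ is an equivalence, and much is known (\cite{H}, \cite{Y2}, \cite{MYY}, \cite{BM2}, \cite{CNY}). Recently Yoshioka \cite{Y3} gave, for Picard number one, a simple lower bound on the degree of $X$ under which the transform of a general stable sheaf is stable up to duality. The strongest of these results use the fact that an equivalence carries Bridgeland stability conditions on $X$ to those on $M$, so that a destabilizing subsheaf can be brought back to $X$.

If $\la w^2\ra>0$, this argument is not available, because most sheaves on $M$ do not come from $X$. The known results mainly concern Hilbert schemes of points, with polarizations near the Hilbert-Chow boundary: see \cite{Sc}, \cite{W}, \cite{St} for tautological bundles, \cite{RZ} for fibres of certain universal bundles, and \cite{R} for transforms of certain bundles of minimal degree. See also \cite{Ma} for the stability of the relative $\Ext^1$ sheaf.

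In this paper we solve the problem when $w$ is large in comparison with $F$. We first state the result for families of vector bundles. Let $H$ be an ample divisor and $w=(r,\xi,a)$ a primitive Mukai vector with $r>0$ and $\la w^2\ra>2r^2$. We define $\beta_w\in\NS(X)_\Q$ and $\omega_w\in\R_{>0}H$ by
\[
\beta_w=\frac{\xi}{r},\qquad(\omega_w^2)=\frac{\la w^2\ra}{r^2}.
\]
Let $\sigma_w$ be Bridgeland's stability condition with central charge $\la e^{\beta_w+\sqrt{-1}\omega_w},\bullet\ra$, and let $M_H^\mu(w)$ be the moduli space of $\mu$-stable vector bundles with Mukai vector $w$. Slopes on $M_H^\mu(w)$ are taken with respect to the Donaldson class of $H$.

\begin{thm}[Subsection \ref{subsect:bundles}]\label{thm:bundles}
Let $K$ be a compact set of pairs $(\beta,\omega)\in\NS(X)_\R\times\R_{>0}H$ with $(\omega^2)>2$, and let $m,\epsilon>0$. There is $r_0$ with the following property. Assume that $w$ is primitive, $r\geq r_0$ and $(\beta_w,\omega_w)\in K$. Let $F\ne0$ be an object of $\sigma_w$-mass at most $m$ whose Harder-Narasimhan factors have phases in $[-\frac12+\epsilon,\frac12-\epsilon]$. Then $\Phi_w(F)$ is a vector bundle on $M_H^\mu(w)$ outside a subset of codimension at least $3$, and
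\[
\text{$\Phi_w(F)$ is $\mu$-semistable}\iff\text{$F$ is $\sigma_w$-semistable}.
\]
If $v(F)$ is primitive, the same equivalence holds for stability.
\end{thm}

Thus Bridgeland's parameters $\beta$ and $\omega$ are the slope and the discriminant of a family of bundles of large rank, and Bridgeland stability is slope stability of the transform by that family.

The general statement covers the whole distinguished component $\Stab^\dagger(X)$. We write the central charge of $\sigma$ as
\begin{equation}\label{eq:Z}
Z_\sigma(x)=-\la\ell_\sigma,x\ra+\sqrt{-1}\la y_\sigma,x\ra .
\end{equation}
We call $\sigma$ \emph{normalized} if $\ell_\sigma,y_\sigma$ are orthonormal, and \emph{adapted to $w$} if moreover $y_\sigma\in\R_{>0}w$. In that case $\ell_\sigma\in w^\perp$ gives the Bayer-Macr\`i class $\theta(\ell_\sigma)$ on the moduli space $M_\sigma(w)$ of $\sigma$-stable objects of phase $\frac12$.

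\begin{thm}[Subsection \ref{subsect:main}]\label{thm:main}
Let $K\subset\Stab^\dagger(X)$ be a compact set of normalized stability conditions, $m>0$ and $0<\epsilon\le\frac12$. There is a constant $C$ with the following property. Let $w$ be a primitive Mukai vector with $\la w^2\ra\geq C$, let $\sigma\in K$ be adapted to $w$, and let $0\ne F\in\cP_\sigma([\epsilon,1-\epsilon])$ have mass at most $m$.
\begin{enumerate}
\item $\Phi_w(F)$ is a vector bundle of rank $\la w,v(F)\ra$ outside a closed subset of $M_\sigma(w)$ of codimension at least $\max\{3,\sqrt{\la w^2\ra}/C\}$.
\item $\Phi_w$ takes the Harder-Narasimhan filtration of $F$ to the slope Harder-Narasimhan filtration of $\Phi_w(F)$ with respect to $\theta(\ell_\sigma)$. In particular, $\Phi_w(F)$ is $\mu$-semistable if and only if $F$ is $\sigma$-semistable.
\item If $v(F)$ is primitive, then $\Phi_w(F)$ is $\mu$-stable if and only if $F$ is $\sigma$-stable.
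\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item There is no assumption on the Picard number or the degree of $X$. Neither $F$ nor $\sigma$ is assumed to be general.
\item For a semistable $F$, the condition on the phase excludes, up to shift, only a neighborhood of the phase at which the rank of $\Phi_w(F)$ vanishes.
\item We do not obtain an explicit $C$. If $F$ is stable and $v(F)$ is not primitive, we prove only that $\Phi_w(F)$ is $\mu$-semistable. The theorem does not cover the limit $c_2\to\infty$ in fixed rank, where its conclusion can fail (Example \ref{ex:Hilb}).
\end{enumerate}
\end{rem}

We bound subsheaves of $\Phi_w(F)$ by restricting them to rational curves. This idea comes from the use of Hecke curves for Picard bundles on moduli spaces of bundles on a curve (see \cite{BBGN}). Our moduli space is not uniruled, but curves which sweep out a divisor are sufficient. We obtain them as pencils of extensions from decompositions $w=a+b$ with $\la a,b\ra=2$. Projective spaces of extensions occur on walls in \cite{BM2}; here, by contrast, $a$ and $b$ span a positive definite plane. The extensions are controlled by Mumford's theorem on zero-cycles, which was applied to moduli spaces on K3 surfaces in \cite{OG} and \cite{SYZ}. Duke's theorem on binary quadratic forms shows that such decompositions exist close to any prescribed direction. This gives the slope inequality up to a small error, and integrality removes the error.

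The paper is organized as follows. In section \ref{sect:stability} we recall facts on stability conditions and moduli spaces, and prove a dimension estimate and a vanishing result. In subsection \ref{subsect:lines} we construct the rational curves, in subsection \ref{subsect:Duke} we find the decompositions of $w$, and in subsection \ref{subsect:main} we prove Theorem \ref{thm:main}. Section \ref{sect:examples} contains the proof of Theorem \ref{thm:bundles} and some examples.

\medskip
{\it Notation.}
\begin{enumerate}
\item ${\bf D}(X)$ is the bounded derived category of coherent sheaves, and $v(E)$ is the Mukai vector of $E\in{\bf D}(X)$.
\item $N:=\Z\oplus\NS(X)\oplus\Z$ is the algebraic Mukai lattice, with $\la(r,D,s)^2\ra=(D^2)-2rs$. It has signature $(2,\rho(X))$, and $\chi(E,F)=-\la v(E),v(F)\ra$. We fix a norm $\|\cdot\|$ on $N_\R$.
\item We set $d(v):=\la v^2\ra/2+1$ and $d(E):=d(v(E))$. If $\la v^2\ra>0$, we set $|v|:=\sqrt{\la v^2\ra}$.
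\item The \emph{stable factors} of an object are the Jordan-H\"older factors $S_i$ of its Harder-Narasimhan factors. Its mass is $\sum_i|Z_\sigma(S_i)|$, and $\phi_\sigma^\pm$ are the largest and the smallest phase of the $S_i$.
\end{enumerate}

\section{Stability conditions and moduli spaces}\label{sect:stability}

\subsection{Stability conditions}
We refer to \cite{Br1} and \cite{Br2}. For $\sigma\in\Stab^\dagger(X)$, the vectors $\ell_\sigma,y_\sigma$ in \eqref{eq:Z} span a positive definite plane $P_\sigma\subset N_\R$ which is not orthogonal to any $(-2)$-vector. The map $\sigma\mapsto(\ell_\sigma,y_\sigma)$ is a local homeomorphism to $N_\R\times N_\R$. We write $\dist$ for Bridgeland's metric, which bounds the change of $\phi^\pm$ and of the logarithm of the mass of every object.

Every $\widetilde{\GL}{}_2^+(\R)$-orbit contains normalized stability conditions. If $\sigma$ is normalized, then $Z_\sigma:P_\sigma\to\C$ is an isometry. Since $P_\sigma^\perp$ is negative definite, we have
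\begin{equation}\label{eq:norm}
\la x,x'\ra=\mathrm{Re}\bigl(Z_\sigma(x)\overline{Z_\sigma(x')}\bigr),\qquad
\la x'^2\ra\leq|Z_\sigma(x')|^2\qquad(x\in P_\sigma,\ x'\in N_\R).
\end{equation}
The vector of $P_\sigma$ with central charge $e^{\pi\sqrt{-1}\phi}$ is
\[
e_\sigma(\phi):=-\cos(\pi\phi)\,\ell_\sigma+\sin(\pi\phi)\,y_\sigma .
\]
A vector $f$ with $\la y_\sigma,f\ra>0$ has a phase $\phi_\sigma(f)\in(0,1)$, and we set $\xi_\sigma(f):=e_\sigma(\phi_\sigma(f)-\frac12)$. Then $\xi_\sigma(f)\in f^\perp$, and
\begin{equation}\label{eq:xi}
\la\xi_\sigma(f),g\ra=|Z_\sigma(g)|\sin\pi(\phi_\sigma(f)-\phi_\sigma(g))\qquad\text{if }\la y_\sigma,g\ra>0.
\end{equation}

From now on $K$ denotes a compact set of normalized stability conditions. Only finitely many $v\in N$ satisfy $\la v^2\ra\geq-2$ and $|Z_\sigma(v)|\leq m$ for some $\sigma\in K$, and $Z_\sigma(v)$ does not vanish on $K$ for such $v\neq0$. Hence there is $c=c(K)>0$ with
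\begin{equation}\label{eq:c}
|Z_\sigma(S)|\geq c\quad\text{for all $\sigma\in K$ and all $\sigma$-stable $S$}.
\end{equation}
It also follows that the objects of mass at most $m$ for some $\sigma\in K$ have only finitely many Mukai vectors.

We use the local structure of walls in the following form.

\begin{lem}[{cf.\ \cite[Prop.\ 9.3]{Br2}}]\label{lem:walls}
Let $\sigma$ be normalized and $f\in N$ with $\la y_\sigma,f\ra>0$. Set $\phi=\phi_\sigma(f)$. The following hold for all normalized $\tau$ in a neighborhood of $\sigma$.
\begin{enumerate}
\item Every $\tau$-semistable object with Mukai vector $f$ is $\sigma$-semistable.
\item An object $F\in\cP_\sigma(\phi)$ with $v(F)=f$ is $\tau$-stable if and only if $\la\xi_\tau(f),v(F')\ra>0$ for all subobjects $0\ne F'\subsetneq F$ in $\cP_\sigma(\phi)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $F$ is semistable for one of $\sigma,\tau$, then its stable factors for the other have bounded mass, and phases close to that of $F$. Their Mukai vectors lie in a finite set. So if $\tau$ is close to $\sigma$, these vectors have the same $\sigma$-phase as $f$. This gives (1). Applying (1) to these finitely many vectors, we see that the $\tau$-stable factors of $F\in\cP_\sigma(\phi)$ lie in $\cP_\sigma(\phi)$. Now (2) follows from \eqref{eq:xi}.
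\end{proof}

\subsection{Moduli spaces and slopes}
Let $M_\sigma(v)$ be the moduli space of $\sigma$-\emph{stable} objects with Mukai vector $v$ and a fixed phase. The phase is $\frac12$ if $\sigma$ is adapted to $v$, and it is continued to nearby stability conditions.

\begin{thm}[{\cite{Y1}, \cite{T}, \cite{MYY}, \cite{BM1}; see \cite[sect.\ 2 and 3]{BM2}}]\label{thm:moduli}
\mbox{}
\begin{enumerate}
\item Stability is open in families. The space $M_\sigma(v)$ is empty, or smooth, quasi-projective and symplectic of pure dimension $2d(v)$. It is an open subset of $M_{\sigma'}(v)$ for $\sigma'$ near $\sigma$. It is non-empty if $\la v^2\ra>0$ and $\sigma$ is general with respect to $v$.
\item Let $w$ be primitive with $\la w^2\ra>0$ and $\sigma$ general with respect to $w$. Then $M_\sigma(w)$ is a projective irreducible symplectic manifold. Mukai's homomorphism $\theta$ is a Hodge isometry from the orthogonal complement of $w$ in $H^*(X,\Z)$ to $H^2(M_\sigma(w),\Z)$. The class $\theta(\ell_\tau)$ is nef for every $\tau$ adapted to $w$ in the closure of the chamber of $\sigma$.
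\end{enumerate}
\end{thm}

Let $w$ be primitive and $\sigma$ adapted to $w$. We choose a general $\sigma'$ near $\sigma$ and set $M=M_{\sigma'}(w)$. The moduli stack $\cM\to M$ is a $\mathbb G_m$-gerbe, and there is a universal object $\cE$ of weight $1$ on $X\times\cM$. We read \eqref{eq:Phi} on $\cM$. Thus $\Phi_w(F)$ has weight $-1$, that is, it is a complex of twisted sheaves on $M$. Since $\Pic(M)$ embeds in $H^2(M,\Q)$, the line bundle $\det\Phi_w(F)$ depends only on $v(F)$. We get a homomorphism
\[
\lambda:N\to\Pic(\cM),\qquad\lambda(v(F))=\det\Phi_w(F).
\]
The weight of $\lambda(x)$ is $-\la w,x\ra$, and $c_1(\lambda(x))=\theta(x)$ for $x\in w^\perp$.

\begin{lem}[cf.\ \cite{MM}]\label{lem:Pic}
$\lambda$ is an isomorphism.
\end{lem}

\begin{proof}
The definition of $c_1\circ\lambda$ makes sense in topological $K$-theory, so it extends to a map $H^*(X,\Z)\to H^2(\cM,\Z)$. There is an exact sequence $0\to H^2(M,\Z)\to H^2(\cM,\Z)\to\Z$, in which the last map is the weight. As $H^*(X,\Z)$ is unimodular and $w$ is primitive, $\la w,H^*(X,\Z)\ra=\Z$. Hence the extended map is bijective by Theorem \ref{thm:moduli} (2).

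Let $L\in\Pic(\cM)$ and let $g\in H^*(X,\Z)$ correspond to $c_1(L)$. A positive power of $L$ has the same weight as some $\lambda(x)$ with $x\in N$. Since $\Pic(M)=\lambda(w^\perp\cap N)$, this power lies in $\lambda(N)$. So a multiple of $g$ lies in $N$, and hence $g\in N$. Then $L\otimes\lambda(-g)$ comes from $M$ and has zero first Chern class, so it is trivial.
\end{proof}

\begin{defn}
Let $U\subset M$ be an open subset whose complement has codimension at least $2$, and $G$ a torsion free sheaf of weight $-1$ over $U$. The \emph{class} of $G$ is the vector $g\in N$ with $\det G=\lambda(g)$.
\end{defn}

Comparing weights gives $\rk G=\la w,g\ra$. Let $V$ be a second such sheaf, of class $f$. By the Fujiki relation, the difference $\mu(G)-\mu(V)$ of the slopes with respect to $\theta(\ell_\sigma)$ is a positive multiple of
\[
\Bigl\la\ell_\sigma,\frac{g}{\la y_\sigma,g\ra}-\frac{f}{\la y_\sigma,f\ra}\Bigr\ra
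=\cot\pi\phi_\sigma(f)-\cot\pi\phi_\sigma(g).
\]
Therefore
\begin{equation}\label{eq:slope}
\mu(G)\geq\mu(V)\iff\phi_\sigma(g)\geq\phi_\sigma(f)\iff\la\xi_\sigma(f),g\ra\leq0 .
\end{equation}
Since $\theta(\ell_\sigma)$ is nef, slope stability can be tested on saturated subsheaves. For large $w$ we may take $U\subset M_\sigma(w)$ by Corollary \ref{cor:compare} below, so the choice of $\sigma'$ plays no role.

\subsection{A dimension estimate}

\begin{lem}\label{lem:Mumford}
Let $Y=\prod_jM_{\tau_j}(v_j)$ be a finite product of moduli spaces, $\sigma\in\Stab^\dagger(X)$ and $\delta>0$. Consider the points $(E_j)\in Y$ for which there are $\sigma$-stable objects $S_1,\dots,S_p$ with
\[
\sum_j[E_j]=\sum_i[S_i]\ \text{ in }K_0(X),\qquad\sum_id(S_i)\leq\sum_jd(v_j)-\delta .
\]
They lie in a countable union of subvarieties of codimension at least $\delta$.
\end{lem}

\begin{proof}
There are countably many choices for the Mukai vectors $u_i$ and the phases of the $S_i$, so we fix them. Let $T$ be an \'etale cover of $Y\times\prod_iM_\sigma(u_i)$ carrying universal families $\cE_j$ and $\mathcal S_i$. We set
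\[
\Gamma=\sum_j\ch_2(\cE_j)-\sum_i\ch_2(\mathcal S_i)\in\CH^2(X\times T)_\Q .
\]
Up to a universal non-zero constant, Mukai's symplectic form is the $2$-form induced from that of $X$ by $\ch_2$ of a universal family \cite[Ch.\ 10]{HL}. So $\Gamma$ induces a symplectic form on $T$. By Mumford's theorem (\cite{Mu}, \cite[Ch.\ 10]{V}), the set of $t\in T$ with $\Gamma_t=0$ in $\CH_0(X)_\Q$ is a countable union of isotropic subvarieties. These have dimension at most $\sum_jd(v_j)+\sum_id(u_i)\leq\dim Y-\delta$.
\end{proof}

If $\sigma$ is normalized and $v=\sum_{i=1}^pv(S_i)$ lies in $P_\sigma$, then \eqref{eq:norm} gives
\begin{equation}\label{eq:defect}
d(v)-\sum_id(S_i)\geq\sum_{i<j}\mathrm{Re}\bigl(Z_\sigma(S_i)\overline{Z_\sigma(S_j)}\bigr)-(p-1).
\end{equation}

\begin{lem}\label{lem:acute}
Let $\sigma\in K$, $v\in N\cap P_\sigma$ and $0<\eta\leq\frac12$. Assume that $\delta:=\frac12c\sin(\pi\eta)|v|-1$ is positive, and let $\tau\in\Stab^\dagger(X)$. Consider the objects of $M_\tau(v)$ which are iterated extensions of $p\geq2$ $\sigma$-stable objects with phases in an interval of length $\frac12-\eta$. They lie in a countable union of subvarieties of codimension at least $\delta$.
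\end{lem}

\begin{proof}
Let $Z_i$ be the central charges of the $p$ objects. By \eqref{eq:c},
\[
\sum_{i<j}\mathrm{Re}(Z_i\overline{Z_j})\geq\frac{\sin\pi\eta}{2}\sum_i|Z_i|\sum_{j\ne i}|Z_j|
\geq\frac{\sin\pi\eta}{2}\,|v|\,(p-1)c .
\]
So the right hand side of \eqref{eq:defect} is at least $(p-1)\delta$, and Lemma \ref{lem:Mumford} applies.
\end{proof}

A closed subset contained in a countable union of subvarieties of codimension at least $\delta$ has itself codimension at least $\delta$. We use this in the next two proofs.

\begin{cor}\label{cor:compare}
Let $\sigma\in K$ and $v\in N\cap P_\sigma$, with $|v|$ larger than a constant depending on $K$. If $\dist(\sigma,\tau)\leq\frac18$, then $M_\tau(v)\setminus M_\sigma(v)$ has codimension at least $3$ in $M_\tau(v)$. In particular $M_\sigma(v)\neq\emptyset$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:acute} with $\eta=\frac14$ to the $\sigma$-stable factors. For the last claim, take $\tau$ general with respect to $v$.
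\end{proof}

\begin{prop}\label{prop:vanishing}
Given $K$, $m>0$ and $0<\eta\le\frac12$, there is $C_1$ with the following property. Let $\sigma\in K$ and $v\in N\cap P_\sigma$ with $|v|\geq C_1$, and let $\phi$ be the phase of $M_\sigma(v)$. Let $F$ have mass at most $m$.
\begin{enumerate}
\item If $\phi_\sigma^+(F)\leq\phi+\frac12-\eta$, then $\{E\in M_\sigma(v)\mid\Hom(E,F)\ne0\}$ has codimension at least $|v|/C_1$.
\item If $\phi_\sigma^-(F)\geq\phi-\frac12+\eta$, then the same holds for $\{E\in M_\sigma(v)\mid\Ext^2(E,F)\ne0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $F$ is stable, of phase $\psi$, and that $|v|>m$. Then $F$ is not isomorphic to any $E\in M_\sigma(v)$.

(1) Let $E\to F$ be non-zero. Then $\phi<\psi$. In the abelian category $\cP_\sigma((\psi-1,\psi])$ the object $F$ has no proper non-zero subobject, so $E\to F$ is surjective. Its kernel $R$ satisfies $|Z_\sigma(R)-Z_\sigma(v)|\leq m$. Hence the phase of $R$ is at least $\phi-\frac\eta2$ if $|v|$ is large. The first Harder-Narasimhan factor $R_1\subset R\subset E$ then has phase in $[\phi-\frac\eta2,\phi]$. The quotient $E/R_1$ is non-zero and lies in $\cP_\sigma([\phi,\psi])$. So $E$ is an iterated extension of at least two stable objects with phases in $[\phi-\frac\eta2,\phi+\frac12-\eta]$, and we apply Lemma \ref{lem:acute}.

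(2) By Serre duality there is a non-zero map $F\to E$. It is injective in $\cP_\sigma([\psi,\psi+1))$. The last Harder-Narasimhan factor $R_1$ of its cokernel has phase in $[\phi,\phi+\frac\eta2]$, and the kernel of $E\to R_1$ is a non-zero object of $\cP_\sigma([\psi,\phi])$. We conclude as before.
\end{proof}

\section{Rational curves and Fourier-Mukai transforms}

\subsection{Lines of extensions}\label{subsect:lines}
In this subsection $\tau\in K$, and $a,b\in N\cap P_\tau$ are vectors such that $\la a,b\ra=2$ and
\[
L:=\min\{|a|,|b|\}-1
\]
is larger than a constant depending only on $K$. We set $w=a+b$, so that
\begin{equation}\label{eq:dw}
d(w)=d(a)+d(b)+1 .
\end{equation}
The angle between $Z_\tau(a)$ and $Z_\tau(b)$ is slightly less than a right angle. We order $a,b$ and choose their phases so that $\frac13\leq\phi_b-\phi_a<\frac12$. The spaces $M_\tau(a)$ and $M_\tau(b)$ are non-empty by Corollary \ref{cor:compare}.

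\begin{prop}\label{prop:ext}
For a very general $(A,B)\in M_\tau(a)\times M_\tau(b)$, the middle term of every non-split exact triangle $A\to E\to B$ is $\tau$-stable.
\end{prop}

\begin{proof}
Let $S_1,\dots,S_p$ be the stable factors of $E$, and assume that $p\geq2$. Their phases lie in $[\phi_a,\phi_b]$. Since $(A,B)$ is very general, Lemma \ref{lem:Mumford} gives $\sum_id(S_i)\geq d(a)+d(b)$. By \eqref{eq:defect} and \eqref{eq:dw},
\begin{equation}\label{eq:p}
\sum_{i<j}\mathrm{Re}\bigl(Z_\tau(S_i)\overline{Z_\tau(S_j)}\bigr)\leq p .
\end{equation}
We rotate $\C$ so that $Z_\tau(a)=|a|$, and write $Z_\tau(S_i)=s_i+\sqrt{-1}t_i$. Then $s_i,t_i\geq0$ and $s_i+t_i\geq c$. Moreover
\[
\sum_is_i=|a|+\frac2{|a|}\geq L,\qquad\sum_it_i=\sqrt{|b|^2-\frac4{|a|^2}}\geq L .
\]
Let $s_{i_0}$ and $t_{j_0}$ be the largest of the $s_i$ and of the $t_i$. For $i\neq i_0$ we have $\sum_{j\ne i}s_j\geq L/2$, and similarly for the $t_i$. So \eqref{eq:p} implies
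\begin{equation}\label{eq:st}
\frac L4\Bigl(\sum_{i\ne i_0}s_i+\sum_{i\ne j_0}t_i\Bigr)\leq p .
\end{equation}
If some index differs from both $i_0$ and $j_0$, then at least $p/3$ indices do, and \eqref{eq:st} gives $Lc\leq12$. This is false for large $L$. Hence $p=2$, $i_0\ne j_0$ and $s_{j_0}+t_{i_0}\leq8/L$.

We set $A'=S_{i_0}$ and $B'=S_{j_0}$. Then $B'$ has the larger phase, so there is an exact triangle $B'\to E\to A'$. Let $Q$ be the cone of the composite $A\to E\to A'$. We have
\[
|Z_\tau(Q)|=|Z_\tau(A')-Z_\tau(A)|\leq 10/L .
\]
By the octahedral axiom there are exact triangles $A'\to Q\to A[1]$ and $B\to Q\to B'[1]$. So $Q\in\cP_\tau([\phi_b,\phi_a+1])$. This interval has length at most $\frac23$, so $|Z_\tau(Q)|\geq c/2$ if $Q\neq0$. For large $L$ we conclude that $Q=0$. Then $A\to E$ is split, which is a contradiction.
\end{proof}

For $(A,B)\in M_\tau(a)\times M_\tau(b)$, the groups $\Ext^i(B,A)$ vanish for $i\ne1,2$, and $\chi(B,A)=-2$. So $\dim\Ext^1(B,A)\geq2$. We take an irreducible affine variety $S$, \'etale over $M_\tau(a)\times M_\tau(b)$, which carries universal families $\mathcal A,\mathcal B$ whose relative Ext sheaves are free. A free summand of rank $2$ of the relative $\Ext^1$ gives an exact triangle
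\begin{equation}\label{eq:family}
\mathcal A\boxtimes\cO_{\PP^1}(1)\to\cE'\to\mathcal B\boxtimes\cO_{\PP^1}
\end{equation}
on $X\times S\times\PP^1$, which is non-split over every point of $S\times\PP^1$. By Proposition \ref{prop:ext}, we may shrink $S$ so that all fibres of $\cE'$ are $\tau$-stable. We get a morphism $\iota:S\times\PP^1\to M_\tau(w)$, together with a lift to the moduli stack. We call its restrictions to the curves $\{s\}\times\PP^1$ \emph{lines}. By \eqref{eq:family},
\begin{equation}\label{eq:degree}
\deg\lambda(x)|_{\PP^1}=-\la a,x\ra\qquad(x\in N).
\end{equation}
As $a\notin\Q w$, this is non-zero for some $x\in w^\perp$, so $\iota$ contracts no line.

\begin{lem}\label{lem:avoid}
Let $Y\subset M_\tau(w)$ be a closed subset. If $Y$ has codimension at least $2$, it does not contain a general line. If $Y$ has codimension at least $3$, it does not meet a general line.
\end{lem}

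\begin{proof}
Since $\ch_2$ is additive in \eqref{eq:family}, the pull-back by $\iota$ of the symplectic form of $M_\tau(w)$ equals the pull-back of the symplectic form of $S$. So the kernel of $d\iota$ is tangent to the lines. As these are not contracted, $\iota$ is generically finite. By \eqref{eq:dw} its image has codimension $1$, which gives the first claim.

Suppose that a component $T$ of $\iota^{-1}(Y)$ dominates $S$. Then the pulled back form has rank $\dim S$ at a general point of $T$. Hence $\dim\iota(T)\geq\dim S=2d(w)-2$, which gives the second claim.
\end{proof}

\begin{prop}\label{prop:bound}
Let $F\in{\bf D}(X)$. Assume that $V=\Phi_w(F)$ is a vector bundle over an open subset $U\subset M_\tau(w)$ whose complement has codimension at least $3$. Let $G\subset V$ be a saturated subsheaf with $\det G=\lambda(g)$.
\begin{enumerate}
\item If $\Hom(A,F)=0$ for a general $A\in M_\tau(a)$, then $\la a,g\ra\geq0$.
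\item If $\Ext^2(B,F)=0$ for a general $B\in M_\tau(b)$, then $\la b,v(F)-g\ra\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
$G$ is a subbundle outside a closed subset of codimension at least $2$. By Lemma \ref{lem:avoid}, a general line lies in $U$, and the maps
\[
\det G\to{\textstyle\bigwedge^{\rk G}}V,\qquad{\textstyle\bigwedge^{\rk(V/G)}}V\to\det(V/G)
\]
are non-zero on it. On this line \eqref{eq:family} gives an exact sequence
\begin{multline*}
\Hom(A,F)\otimes\cO(-1)\to\Ext^1(B,F)\otimes\cO\to V|_{\PP^1}\\
\to\Ext^1(A,F)\otimes\cO(-1)\to\Ext^2(B,F)\otimes\cO .
\end{multline*}
In case (1), all summands of $V|_{\PP^1}$ have degree at most $0$. So $-\la a,g\ra\leq0$ by \eqref{eq:degree}. In case (2), all summands have degree at least $-1$. So
\[
-\la a,v(F)-g\ra\geq-\rk(V/G)=-\la a+b,v(F)-g\ra.\qedhere
\]
\end{proof}

\subsection{Decompositions of a large Mukai vector}\label{subsect:Duke}
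Setting $a=(w+z)/2$ and $b=(w-z)/2$, the decompositions $w=a+b$ with $\la a,b\ra=2$ correspond to the vectors $z\in w+2N$ with $\la z^2\ra=\la w^2\ra-8$. We show that these occur in all directions.

We write $[A,B,C]$ for the binary form $Ax^2+Bxy+Cy^2$. Let $\mathcal V$ be the set of real forms of discriminant $B^2-4AC=1$. It is the quotient of $\SL_2(\R)$ by the diagonal subgroup.

\begin{thm}[{Duke \cite{D}; \cite{ELMV}}]\label{thm:Duke}
Let $\Omega\subset\mathcal V$ be a non-empty open subset. For every sufficiently large discriminant $\Delta$, there is a primitive integral form $q$ of discriminant $\Delta$ with $q/\sqrt\Delta\in\Omega$.
\end{thm}

For non-square $\Delta$ this follows from the equidistribution of closed geodesics in the unit tangent bundle of the modular surface, which is proved in \cite{ELMV} for all non-square discriminants. The case $\Delta=k^2$ is elementary. We may assume that $\Omega$ is $\SL_2(\Z)$-invariant. The translates of the line $\{[0,1,t]\mid t\in\R\}$ are dense in $\mathcal V$, so $\Omega$ contains an interval of this line. For large $k$ the interval contains some $t=j/k$ with $\gcd(j,k)=1$, and we take $q=[0,k,j]$.

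\begin{prop}\label{prop:dense}
Let $\Omega$ be a non-empty open subset of $\{z\in N_\R\mid\la z^2\ra=1\}$. For every $w\in N$ with $\la w^2\ra$ sufficiently large, there is $z\in w+2N$ such that $\la z^2\ra=\la w^2\ra-8$ and $z/|z|\in\Omega$.
\end{prop}

\begin{proof}
(1) We first reduce to binary forms. The statement is invariant under isometries of $N$. Applying $e^{kH}$ with $H$ ample and $k\gg0$, we may assume that $\Omega$ contains a vector whose $\NS(X)_\R$-component has positive square. Since $\Omega$ is open, we may assume that this component is a real multiple of some $D_0\in\NS(X)$. We set $(D_0^2)=2e>0$.

Let $w=(r_w,D_w,s_w)$. We choose $D_1\equiv D_w\bmod4\NS(X)$ in a fixed finite set of representatives, and look for $z$ of the form
\[
z=(r,D,s),\quad D\in D_1+2\Z D_0,\quad r\equiv r_w,\ s\equiv s_w\bmod 2 .
\]
The integer $\kappa=2e(D^2)-(D\cdot D_0)^2$ depends only on $D_1$. We set
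\[
q_z=[er,(D\cdot D_0),s],\qquad\Delta=2e(\la w^2\ra-8)-\kappa .
\]
Then $z\mapsto q_z$ is a bijection from the vectors of this form with $\la z^2\ra=\la w^2\ra-8$ to the set $\mathcal R$ of integral forms $[A,B,C]$ of discriminant $\Delta$ with
\begin{equation}\label{eq:cong}
A\equiv er_w\bmod2e,\qquad B\equiv(D_1\cdot D_0)\bmod4e,\qquad C\equiv s_w\bmod2 .
\end{equation}
The map $[A,B,C]\mapsto\sqrt{2e}\,(\frac Ae,\frac B{2e}D_0,C)$ sends $\mathcal V$ to the quadric $\la z^2\ra=1$, and its image meets $\Omega$. Let $\Omega_1\subset\mathcal V$ be a non-empty open set whose closure is compact and maps into $\Omega$. Since $D_1$ is bounded, for large $\la w^2\ra$ it suffices to find $q\in\mathcal R$ with $q/\sqrt\Delta\in\Omega_1$.

(2) The set $\mathcal R$ is not empty. Indeed, for $D=D_1$ the equation for $z$ reads $rs=k$ with an integer $k\equiv r_ws_w\bmod4$. We take $(r,s)=(1,k)$ if $r_w$ is odd, $(k,1)$ if $s_w$ is odd, and $(2,k/2)$ if both are even. This gives $q_1=[A_1,B_1,C_1]\in\mathcal R$ whose content $h$ divides $2e$.

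(3) Every integral form $q$ of discriminant $\Delta$ and content $h$ is $\SL_2(\Z)$-equivalent to a member of $\mathcal R$. To see this, let $\gamma\in\GL_2(\Z_p)$ act by $q\mapsto(\det\gamma)^{-1}q\circ\gamma$. This action is transitive on the primitive forms over $\Z_p$ of discriminant $\Delta/h^2$. Indeed, such a form represents a unit, so it is equivalent to $[1,B,C]$ with $B\in\{0,1\}$ of the parity of $\Delta/h^2$. Hence for each prime $p\mid2e$, the form $q$ is $\SL_2(\Z_p)$-equivalent to $[tA_1,B_1,t^{-1}C_1]$ for some $t\in\Z_p^\times$. The latter form satisfies \eqref{eq:cong} at $p$. The claim follows because $\SL_2(\Z)\to\SL_2(\Z/4e)$ is surjective.

(4) The principal congruence subgroup $\Gamma$ of level $4e$ preserves $\mathcal R$. By the ergodicity of the geodesic flow, the open set $\Gamma\Omega_1$ is dense in $\mathcal V$. It has finitely many $\SL_2(\Z)$-translates, and their intersection $\Omega_2$ is open, dense and $\SL_2(\Z)$-invariant. By Theorem \ref{thm:Duke} for the discriminant $\Delta/h^2$, there is a form $q$ of discriminant $\Delta$ and content $h$ with $q/\sqrt\Delta\in\Omega_2$. By (3) we may assume that $q\in\mathcal R$. Since $\Omega_2\subset\Gamma\Omega_1$, a $\Gamma$-translate of $q$ has the required property.
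\end{proof}

\subsection{Preservation of stability}\label{subsect:main}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
For $E\in M_\sigma(w)$, comparison of phases and Serre duality give $\Ext^i(E,F)=0$ for $i\ne0,1,2$. By Proposition \ref{prop:vanishing} with $\phi=\frac12$ and $\eta=\epsilon$, the groups for $i=0,2$ vanish outside a closed subset of codimension at least $|w|/C_1$. The claim follows by base change.
\end{proof}

The remaining parts are proved by a compactness argument. We consider the following data, indexed by $k=1,2,\dots$:
\begin{itemize}
\item primitive Mukai vectors $w_k$ with $|w_k|\to\infty$, and stability conditions $\sigma_k$ adapted to $w_k$ which converge to $\sigma\in\Stab^\dagger(X)$;
\item objects $F_k\in\cP_{\sigma_k}([\epsilon,1-\epsilon])$ of bounded mass, with a fixed Mukai vector $f$;
\item saturated subsheaves $0\ne G_k\subsetneq\Phi_{w_k}(F_k)$ of class $g_k$, over the open sets given by Theorem \ref{thm:main} (1).
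\end{itemize}
We set $y=y_\sigma=\lim w_k/|w_k|$.

\begin{lem}\label{lem:limit}
Let $\tau$ be normalized, with $y_\tau=y$ and $\dist(\sigma,\tau)<\frac18$, and let $0<\psi<1$. Assume that one of the following holds for all large $k$:
\begin{enumerate}
\item $\psi\geq\frac12$ and $\phi_\tau^+(F_k)\leq\psi$;
\item $F_k$ is $\tau$-semistable of phase $\psi$.
\end{enumerate}
Then
\[
\liminf_{k\to\infty}\ \bigl\la e_\tau(\psi-\tfrac12),\,g_k/\|g_k\|\bigr\ra\geq0 .
\]
\end{lem}

\begin{proof}
Fix $\phi\in(0,\frac12)$. The vector $2\sin(\pi\phi)e_\tau(\phi)-y$ has square $1$. Applying Proposition \ref{prop:dense} to shrinking neighborhoods of it, we get decompositions $w_k=a_k+b_k$ for large $k$, with $\la a_k,b_k\ra=2$ and
\[
\frac{a_k}{|w_k|}\to\sin(\pi\phi)\,e_\tau(\phi),\qquad
\frac{b_k}{|w_k|}\to\cos(\pi\phi)\,e_\tau(\phi+\tfrac12).
\]
The planes $\R a_k+\R b_k$ converge to $P_\tau$. So there are stability conditions $\tau_k\to\tau$, adapted to $w_k$, with $a_k,b_k\in P_{\tau_k}$. The $\tau_k$-phases of $a_k$ and $b_k$ tend to $\phi$ and $\phi+\frac12$.

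All $\sigma_k$ and $\tau_k$ lie in one compact set, the $\tau_k$-masses of the $F_k$ are bounded, and $|a_k|,|b_k|\to\infty$. Thus subsection \ref{subsect:lines} applies to $(\tau_k,a_k,b_k)$ for large $k$. By Corollary \ref{cor:compare} and Theorem \ref{thm:main} (1), the bundle $\Phi_{w_k}(F_k)$ and its subsheaf $G_k$ are defined outside a subset of codimension at least $3$ in $M_{\tau_k}(w_k)$.

In case (1), we take $\phi=\psi-\frac12+\eta$ with $\eta>0$ small. By Proposition \ref{prop:vanishing} (1), $\Hom(A,F_k)=0$ for a general $A\in M_{\tau_k}(a_k)$ and large $k$. Proposition \ref{prop:bound} (1) gives $\la a_k,g_k\ra\geq0$. Hence $\liminf\la e_\tau(\phi),g_k/\|g_k\|\ra\geq0$, and we let $\eta\to0$.

In case (2), we may assume that $\psi<\frac12$, and we take $\phi=\psi-\eta$. By Proposition \ref{prop:vanishing} (2), $\Ext^2(B,F_k)=0$ for a general $B\in M_{\tau_k}(b_k)$ and large $k$. Proposition \ref{prop:bound} (2) gives $\la b_k,f-g_k\ra\geq0$. The vectors $(f-g_k)/\|g_k\|$ are bounded, because $g_k$ is a non-zero lattice vector. Letting $k\to\infty$ and then $\eta\to0$, we get
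\[
\liminf\ \bigl\la e_\tau(\psi+\tfrac12),\,(f-g_k)/\|g_k\|\bigr\ra\geq0 .
\]
This is the claim, since $e_\tau(\psi+\frac12)=-e_\tau(\psi-\frac12)$ is orthogonal to $f$.
\end{proof}

\begin{prop}\label{prop:key}
Given $K,m,\epsilon$, there is $C$ such that the following holds in the situation of Theorem \ref{thm:main}. If $F$ is $\sigma$-stable and $0\neq G\subsetneq\Phi_w(F)$ is a saturated subsheaf with $\mu(G)\geq\mu(\Phi_w(F))$, then the class of $G$ lies in $\Q\,v(F)$.
\end{prop}

\begin{proof}
Suppose not. Since $K$ is compact and there are finitely many possibilities for $v(F)$, we obtain data as above such that $F_k$ is $\sigma_k$-stable, $g_k\notin\Q f$ and, by \eqref{eq:slope},
\begin{equation}\label{eq:destab}
\la\xi_{\sigma_k}(f),g_k\ra\leq0 .
\end{equation}

(1) \emph{The sequence $g_k$ is bounded.} Otherwise we may assume that $\|g_k\|\to\infty$ and $g_k/\|g_k\|\to\hat g\neq0$. Comparing ranks gives $0<\la w_k,g_k\ra<\la w_k,f\ra$, so $\la y,\hat g\ra=0$. For $0<\psi<1$, the coefficient of $\ell_\tau$ in $e_\tau(\psi-\frac12)$ is negative. Hence \eqref{eq:destab} implies $\la\ell_\sigma,\hat g\ra\geq0$.

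Let $\tau$ be normalized and close to $\sigma$, with $y_\tau=y$. Then $\phi_\tau^+(F_k)\leq1-\frac\epsilon2$ for large $k$, and case (1) of Lemma \ref{lem:limit} gives $\la\ell_\tau,\hat g\ra\leq0$. The positive multiples of these $\ell_\tau$ fill a neighborhood of $\ell_\sigma$ in $y^\perp$. So the linear form $\la\bullet,\hat g\ra$ on $y^\perp$ has a local maximum at $\ell_\sigma$, and therefore vanishes. Thus $\hat g\in\R y\cap y^\perp=0$, which is a contradiction.

(2) Since $g_k\in N$, we may now assume that $g_k=g$ is constant. By Lemma \ref{lem:walls} (1), we may assume that all $F_k$ lie in $\cP_\sigma(\phi_\sigma(f))$. The Mukai vectors of their proper non-zero subobjects in this category lie in a finite set. So we may also assume that these vectors form a set $\Sigma$ which does not depend on $k$.

For $\xi\in f^\perp\subset N_\R$ close to $\xi_\sigma(f)$, let $\tau(\xi)$ be the normalized stability condition near $\sigma$ with
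\[
y_{\tau(\xi)}=y,\qquad\ell_{\tau(\xi)}\in\R_{>0}(\la\xi,y\ra y-\xi).
\]
Then $\xi_{\tau(\xi)}(f)$ is a positive multiple of $\xi$. Let $W$ be a small open neighborhood of $\xi_\sigma(f)$ in $f^\perp$, and set
\[
\Xi=\{\xi\in W\mid\la\xi,f'\ra>0\text{ for all }f'\in\Sigma\}.
\]
This is an open subset of $f^\perp$. If $\xi\in\Xi$, then every $F_k$ is $\tau(\xi)$-stable by Lemma \ref{lem:walls} (2), and case (2) of Lemma \ref{lem:limit} gives $\la\xi,g\ra\geq0$.

On the other hand, $F_k$ is $\sigma_k$-stable, so $\xi_{\sigma_k}(f)\in\Xi$ for large $k$, again by Lemma \ref{lem:walls} (2). By \eqref{eq:destab}, the linear form $\la\bullet,g\ra$ on $f^\perp$ has a local minimum at this point. So it vanishes, and $g\in\Q f$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2), (3)]
Assume first that $F$ is $\sigma$-stable, and set $f=v(F)$. A subsheaf whose class lies in $\Q f$ has the same slope as $\Phi_w(F)$. So $\Phi_w(F)$ is $\mu$-semistable by Proposition \ref{prop:key}. The class of a proper non-zero saturated subsheaf of the same slope would be a vector $tf\in N$ with $0<t<1$. Hence $\Phi_w(F)$ is $\mu$-stable if $f$ is primitive.

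In general, the stable factors $S_i$ of $F$ also satisfy the hypotheses of the theorem. By (1), outside a subset of codimension at least $3$, the bundle $\Phi_w(F)$ has a filtration by subbundles with quotients $\Phi_w(S_i)$. These quotients are non-zero and $\mu$-semistable. By \eqref{eq:slope}, their slopes are ordered in the same way as the phases of the $S_i$. This proves (2). It also shows that $\Phi_w(F)$ is not $\mu$-stable if $F$ has more than one stable factor, which completes the proof of (3).
\end{proof}

\section{Examples}\label{sect:examples}

\subsection{Families of stable vector bundles}\label{subsect:bundles}

\begin{proof}[Proof of Theorem \ref{thm:bundles}]
We write $(\beta,\omega)=(\beta_w,\omega_w)$. The real and imaginary parts
\[
\bigl(1,\beta,\tfrac12((\beta^2)-(\omega^2))\bigr),\qquad(0,\omega,(\beta\cdot\omega))
\]
of $e^{\beta+\sqrt{-1}\omega}$ are orthogonal, both have square $(\omega^2)$, and the first equals $w/r$. We multiply the central charge of $\sigma_w$ by $\sqrt{-1}/\sqrt{(\omega^2)}$ and add $\frac12$ to all phases. The result is a stability condition $\sigma$ adapted to $w$. Its class $\theta(\ell_\sigma)$ is a positive multiple of the Donaldson class $\theta(0,H,(\beta\cdot H))$. These $\sigma$ lie in a compact set, and $\la w^2\ra>2r^2$.

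By \cite[Thm.\ 0.2]{H}, the $\sigma_w$-stable objects of phase $1$ are the sheaves $\C_x$ and the objects $E[1]$, where $E$ is a $\mu$-stable vector bundle with $(c_1(E)\cdot H)=(\beta\cdot H)\rk E$. Hence $M_\sigma(w)=M_H^\mu(w)$, and Theorem \ref{thm:main} applies.
\end{proof}

In the large volume limit we recover Gieseker stability.

\begin{cor}\label{cor:Gieseker}
Let $F$ be a torsion free sheaf whose Harder-Narasimhan factors for Gieseker stability have positive degree. There is $u_0$ such that the following holds for every $u_1>u_0$. Let $w=(r,0,-a)$ be primitive, with $u_0\leq a/r\leq u_1$ and $r$ sufficiently large. Then $\Phi_w$ takes the Gieseker Harder-Narasimhan filtration of $F$ to the slope Harder-Narasimhan filtration of $\Phi_w(F)$ on $M_H^\mu(w)$.
\end{cor}

\begin{proof}
We have $\beta_w=0$ and $(\omega_w^2)=2a/r$. If $a/r$ is large, the Gieseker factors of $F$ are $\sigma_w$-semistable, with decreasing phases in $(0,\frac12)$ (\cite[Prop.\ 14.2]{Br2}, \cite[sect.\ 6]{T}). We apply Theorem \ref{thm:bundles}.
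\end{proof}

For smaller values of $a/r$, the transform of a $\mu$-stable sheaf can be unstable.

\begin{ex}
Assume that $\Pic(X)=\Z H$ and $(H^2)=2n$. Let $Z$ be a subscheme of length $k>3n$ of a smooth curve $D\in|H|$. There is an exact sequence
\begin{equation}\label{eq:IZ}
0\to\cO_X(H)\to I_Z(2H)\to\cO_D(2H-Z)\to0 .
\end{equation}
Let $w=(r,0,-a)$ be primitive and $\omega_w=tH$, so that $nt^2=a/r$. The outer terms of \eqref{eq:IZ} have central charges
\[
\frac ar-n-1+2nt\sqrt{-1},\qquad k-3n+2nt\sqrt{-1}.
\]
They are $\sigma_w$-stable, because $2nt$ is the least positive imaginary part of a central charge and they have no subobject of phase $1$.

Let $a/r$ lie in a compact subinterval of $(n+1,k-2n+1)$. Then both phases lie in $(0,\frac12)$, and \eqref{eq:IZ} is the Harder-Narasimhan filtration. So for large $r$ the bundle $\Phi_w(I_Z(2H))$ is unstable, with two $\mu$-stable Harder-Narasimhan factors. By Corollary \ref{cor:Gieseker}, it is $\mu$-semistable for large $r$ if $a/r$ lies in a compact interval sufficiently far to the right.
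\end{ex}

\subsection{Wall crossing as a change of polarization}
Let $\sigma_0$ be normalized and $f$ a primitive Mukai vector with $\la y_{\sigma_0},f\ra>0$. Let $K$ be a small compact neighborhood of $\sigma_0$ among the normalized stability conditions. We take a large primitive $w$ with $w/|w|$ close to $y_{\sigma_0}$.

The $\sigma\in K$ adapted to $w$ are parametrized by the unit vectors $\ell_\sigma\in w^\perp$ near $\ell_{\sigma_0}$. The spaces $M_\sigma(w)$ agree in codimension $2$ by Corollary \ref{cor:compare}. So for $F\in\cP_{\sigma_0}(\phi_{\sigma_0}(f))$ with $v(F)=f$, the bundle $\Phi_w(F)$ does not depend on $\sigma$. By Theorem \ref{thm:main}, it is $\mu$-stable with respect to $\theta(\ell_\sigma)$ exactly when $F$ is $\sigma$-stable. The rays through $\xi_\sigma(f)$ fill a neighborhood of $\xi_{\sigma_0}(f)$ in $f^\perp$, so every chamber for $f$ adjacent to $\sigma_0$ occurs. Thus every wall crossing for $f$ is a change of polarization for one family of bundles.

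For example, let $F$ be a shift of $\C_x$. We find that $\cE^\vee|_{\{x\}\times M}$ is, up to shift, $\mu$-stable with respect to $\theta(\ell_\sigma)$ if and only if $\C_x$ is $\sigma$-stable.

\subsection{The Hilbert scheme of points}
It is not enough to assume that $\la w^2\ra$ is large.

\begin{ex}\label{ex:Hilb}
Let $w=(1,0,1-k)$, so that the moduli space of stable sheaves is the Hilbert scheme $X^{[k]}$, and let $F=\cO_X(H)$. For every $Z\in X^{[k]}$ we have $\Hom(I_Z,F)=H^0(\cO_X(H))\neq0$ and $\dim\Ext^1(I_Z,F)=k$. So $\Phi_w(F)$ is not a shift of a sheaf on any non-empty open subset, however large $k$ is. Here $(\omega_w^2)=2k-2$, and $(\beta_w,\omega_w)$ leaves every compact set.
\end{ex}

\end{document}
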